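\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbf{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathsf{L}}

\title[Elastic bodies and partial boundary data]{Uniqueness of a compact isotropic elastic body from partial boundary measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we show that a compact isotropic elastic body is determined by the displacements which forces on an arbitrarily small part of its surface produce on the same part during a finite time. The manifold, its metric, the density and both Lam\'e parameters are unknown and merely smooth. No assumption is made about convexity, conjugate points or trapped rays. This extends the theorem of Belishev and Kurylev to the elastic wave equation, whose two wave speeds obstruct the boundary control method. The proof is based on a uniqueness theorem of Holmgren type for the kernel of an operator that intertwines two Lam\'e operators.
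\end{abstract}

\maketitle

\section{Introduction}

We study an inverse problem for elastic waves. An unknown solid body is pushed on a small part of its surface, and the resulting motion is recorded on that part for a finite time. The rest of the surface is free and inaccessible. We prove that if the material is smooth and isotropic, then these measurements determine the shape of the body, its density and both Lam\'e parameters. Nothing is assumed about the rays along which the waves travel.

In seismology the body is the Earth, and the measurement region is the area covered by an array of instruments. Pavlechko and Saksala \cite{PS} treated a geometric model of this situation. They showed that a Riemannian manifold with strictly convex boundary is determined by the travel times from all of its points to an open part of the boundary, and that this fails without convexity. Their model keeps one wave speed. As they point out, an isotropic solid has two: that of pressure ($P$) waves and that of the slower shear ($S$) waves.

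The passage from one speed to two is a real difficulty. For scalar waves the boundary control method extracts the travel times of interior points from boundary measurements, and for this reason the scalar problem can be solved in every geometry. For elastic waves this extraction breaks down. The earlier uniqueness theorems for elastic waves with partial data that we know of need either a hypothesis on the rays or piecewise analytic coefficients. Our purpose is to remove these hypotheses.

\subsection{Main theorem and the assumptions}

By an \emph{elastic body} we mean a tuple $(M,g,\lambda,\mu,\rho)$, where $(M,g)$ is a smooth, compact and connected Riemannian manifold of dimension $n\geq 2$ with non-empty smooth boundary, and $\lambda,\mu,\rho\in C^\infty(M)$ satisfy
\begin{equation}\label{eq:positive}
\rho>0,\qquad \mu>0,\qquad n\lambda+2\mu>0 .
\end{equation}
An \emph{isomorphism} of elastic bodies, or of open subsets of them, is a Riemannian isometry that preserves $\lambda$, $\mu$ and $\rho$. The strain and the stress of a vector field $u$ are
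\[
\eps(u)=\tfrac12\mathcal L_ug,\qquad \sigma(u)=\lambda(\Div u)g+2\mu\,\eps(u).
\]
We raise and lower indices with $g$. The Lam\'e operator and the boundary traction are
\[
Lu=-\rho^{-1}\Div\sigma(u),\qquad Nu=\sigma(u)\nu,
\]
where $\nu$ is the outward unit normal. The wave speeds are $c_P=\sqrt{(\lambda+2\mu)/\rho}$ and $c_S=\sqrt{\mu/\rho}$, and \eqref{eq:positive} gives $c_P>c_S$. For $a\in\{P,S\}$ we write $d_a$ for the travel time, that is, the distance function of $c_a^{-2}g$.

Let $\Gamma\subset\p M$ be open and non-empty, and let $T>0$. For a smooth force $f$ with compact support in $(0,2T)\times\Gamma$, let $u^f$ solve
\[
\p_t^2u+Lu=0 \text{ in } M,\qquad Nu=f \text{ on }\p M,\qquad u=0\text{ for } t\leq0 .
\]
The \emph{partial boundary data} consist of $\Gamma$ with its first fundamental form and the map
\[
\Lambda\colon f\mapsto u^f|_{(0,2T)\times\Gamma}.
\]
When two bodies are compared, the objects attached to them carry an index $i\in\{1,2\}$.

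\begin{definition}\label{def:data}
The partial boundary data of two elastic bodies coincide if there is a Riemannian isometry $\phi\colon\Gamma_1\to\Gamma_2$ such that $\Lambda_2\phi_*=\phi_*\Lambda_1$. Here $\phi_*$ acts as $d\phi$ on tangential vectors and takes $\nu_1$ to $\nu_2$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(M_i,g_i,\lambda_i,\mu_i,\rho_i)$, $i\in\{1,2\}$, be elastic bodies with non-empty open measurement regions $\Gamma_i\subset\p M_i$, and let
\begin{equation}\label{eq:time}
T>\max_{x\in M_i}d_{S,i}(x,\Gamma_i),\qquad i\in\{1,2\}.
\end{equation}
If the partial boundary data coincide in the sense of Definition \ref{def:data}, then $\phi$ extends to a Riemannian isometry $\Psi\colon M_1\to M_2$ such that
\[
\lambda_1=\lambda_2\circ\Psi,\qquad \mu_1=\mu_2\circ\Psi,\qquad \rho_1=\rho_2\circ\Psi .
\]
\end{theorem}

In classical elasticity no freedom remains.

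\begin{corollary}\label{cor:euclid}
Let $M_1,M_2\subset\R^n$ be elastic bodies with the Euclidean metric. Suppose that their boundaries share a non-empty open set $\Gamma$ on which their outward normals agree. If \eqref{eq:time} holds and $\Lambda_1=\Lambda_2$, then $M_1=M_2$, $\lambda_1=\lambda_2$, $\mu_1=\mu_2$ and $\rho_1=\rho_2$.
\end{corollary}

\begin{remark}
The boundary may be non-convex or disconnected. Thus the body may contain unknown cavities, or have the horseshoe shape of the counterexample in \cite{PS}. We prove uniqueness only, and we do not treat general anisotropic stiffness tensors.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{thm:main}}

Equal data give a unitary operator $J$ that takes the waves of one body to the waves of the other. The task is to show that $J$ is induced by a map of the manifolds. To this end we study the support $F\subset M_1\times M_2$ of its kernel.

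In Section \ref{sec:support} we prove that every exterior normal $(\xi,\eta)$ of $F$ satisfies $c_{a,1}|\xi|=c_{b,2}|\eta|$ for some $a,b\in\{P,S\}$. The cases $a\neq b$ allow the support to spread, as if $J$ converted one type of wave into the other.

In Section \ref{sec:local} we show that $J$ is local near $\Gamma$, and near the edge of any ball in which it is already known to be induced by an isomorphism. Let $r$ be the distance of $F$ from the graph of a suitable map, and let $e$ measure the failure of this map to preserve the two travel time metrics. We prove two estimates of the form
\[
r_{\mathrm{new}}\leq C(e+\delta r),\qquad e\leq Cr^{9/5},
\]
where $\delta$ is small and $r_{\mathrm{new}}$ refers to a slightly smaller region. The first one comes from barriers whose normals always have $|\xi|$ close to $|\eta|$, so that the cases $a\neq b$ never occur. Such barriers exist because $n\geq2$. The second one comes from approximating $J$ by a first order differential operator. Iteration gives $r=0$.

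In Section \ref{sec:proof} we continue the resulting local isomorphism to the whole body.

\subsection{Two wave speeds obstruct the boundary control method}\label{sec:example}

The scalar method rests on an equivalence. A wave is invisible on an open set $Z$ during the time interval $(-t,t)$ if and only if its initial data vanish within travel time $t$ of $Z$. In elasticity this fails for either choice of the travel time, already for constant coefficients in $\R^n$. Indeed, take zero initial velocity and an initial displacement supported near a point $x$. If the displacement is a gradient, then the wave solves the scalar equation with speed $c_P$ and reaches $Z$ at a time close to $d_P(x,Z)$. If it is divergence free, then the speed is $c_S$, and the wave stays invisible until a time close to $d_S(x,Z)$. With variable coefficients the two types of waves are coupled, so they cannot be treated one at a time.

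\section{Some related inverse problems from seismology}

We briefly review the earlier work and the origin of our tools.

\subsection{Related problems with one wave speed}

The boundary control method is due to Belishev \cite{Be1}. Belishev and Kurylev \cite{BK} used it to determine a Riemannian manifold from scalar boundary data, and for smooth metrics it relies on the unique continuation theorem of Tataru \cite{Ta}. We refer to \cite{KKL} for this theory, including partial data. The method extends to systems with a single speed, such as Maxwell's equations with scalar impedance \cite{KLS} and connection Laplacians \cite{KOP}. Its geometric step, the recovery of a manifold from the travel times of interior points, has become a subject of its own \cite{Iv,PS}. For elliptic equations with scalar principal part, uniqueness from one boundary patch in dimensions $n\geq3$ was obtained in the recent preprints \cite{OA}.

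\subsection{Related problems for elastic waves}

Rachele determined the elastic parameters at the boundary \cite{Ra1}, and in the interior under simplicity and curvature assumptions \cite{Ra2,Ra3}. Hansen and Uhlmann \cite{HU} recovered the lens relations of the two speeds. Stefanov, Uhlmann and Vasy \cite{SUV} recovered the speeds from partial data in a region foliated by strictly convex surfaces, and Bhattacharyya \cite{Bh} treated the density under a foliation condition. These two papers are the closest predecessors of Theorem \ref{thm:main}. Piecewise analytic media were treated in \cite{HNZ}. Recent results concern the rigidity of homogeneous media \cite{ISY}, travel times in elliptically anisotropic planar media \cite{ISS}, and non-trapping media probed by non-linear waves \cite{UZ}. For the static problem on a Euclidean domain see \cite{NU,ER,IY,DD}.

The controllability of the Lam\'e system, and the obstruction described in Section \ref{sec:example}, are discussed in \cite{BL,Be2}. Our main external tool is the unique continuation theorem of Eller, Isakov, Nakamura and Tataru \cite{EINT}. The construction of $J$ uses two standard ingredients of the boundary control method, the Blagoveshchenskii identity and approximate controllability. The study of the kernel of an intertwining operator goes back to the one-dimensional theory of Gel'fand and Levitan \cite{GL}. The formulation of unique continuation through the normals of a support is taken from H\"ormander \cite[Sections 8.5 and 8.6]{Ho1}, and our use of test functions is borrowed from the theory of viscosity solutions.

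\section{Operators that intertwine two Lam\'e operators}\label{sec:support}

Let $\HH=L^2(M,TM;\rho\,dV)$, with inner product $(\cdot,\cdot)$. By \eqref{eq:positive} and Korn's inequality \cite{CJ}, the energy form $\EE(u,v)=\int_M\langle\sigma(u),\eps(v)\rangle\,dV$ is non-negative and $\EE(u,u)+(u,u)$ is comparable to $\|u\|_{H^1}^2$. Green's formula reads
\begin{equation}\label{eq:green}
\EE(u,v)=(Lu,v)+\int_{\p M}\langle Nu,v\rangle\,dS .
\end{equation}
We denote by $\LL$ the self-adjoint operator of this form. It is $L$ with the boundary condition $Nu=0$. We also set
\[
h_a(x,\xi)=c_a(x)^2|\xi|_g^2,\qquad a\in\{P,S\}.
\]

The \emph{support} $F$ of a bounded operator $J\colon\HH_1\to\HH_2$ is the complement in $M_1\times M_2$ of the union of all products $O_1\times O_2$ of open sets with $1_{O_2}J1_{O_1}=0$. A covering argument gives
\begin{equation}\label{eq:cover}
1_{K_2}J1_{K_1}=0\quad\text{if $K_1\times K_2$ is compact and disjoint from $F$.}
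\end{equation}
The goal of this section is the following result.

\begin{theorem}\label{thm:normal}
Let $J\colon\HH_1\to\HH_2$ be unitary with $J\LL_1=\LL_2J$, and let $F$ be its support. Let $\varphi$ be a smooth real function defined near a point $(x_0,y_0)\in F\cap(M_1^{int}\times M_2^{int})$. If $\varphi|_F$ has a local maximum at this point, then there are $a,b\in\{P,S\}$ such that
\[
h_{a,1}\big(x_0,d_x\varphi(x_0,y_0)\big)=h_{b,2}\big(y_0,d_y\varphi(x_0,y_0)\big).
\]
\end{theorem}

\subsection{Unique continuation for elastic waves}

For the Euclidean metric in dimension three the next proposition is due to \cite{EINT}. We recall their argument in order to show that it applies on a manifold. It is essential for us that it covers the hypersurfaces which lie between the two characteristic cones.

\begin{proposition}\label{prop:uc}
Let $u$ be a smooth solution of $\p_t^2u+Lu=0$ near an interior point $(t_0,x_0)\in\supp u$, and let $\Phi$ be a smooth real function. If $\Phi|_{\supp u}$ has a local maximum at $(t_0,x_0)$, then $(\p_t\Phi)^2=h_a(x_0,d_x\Phi)$ at this point for some $a\in\{P,S\}$.
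\end{proposition}

\begin{proof}
Regard $u$ as a one-form, and put $v=\Div u$, $w=du$ and $Z=\rho^{-1}\nabla\mu$. Modulo terms of order zero in $(u,v,w)$ we have
\[
\nabla^j\nabla_ju\equiv dv-d^*w,\qquad 2\Div\eps(u)\equiv2dv-d^*w,\qquad \eps(u)(Z,\cdot)\equiv d\langle u,Z\rangle .
\]
Therefore
\[
\p_t^2u\equiv c_P^2\,dv-c_S^2\,d^*w+2d\langle u,Z\rangle .
\]
We apply $\Div$ and $d$ to this equation. By the first identity above, $\Delta_g\langle u,Z\rangle$ is of first order in $(u,v,w)$. Also $dw=0$. Hence in local coordinates the components of $U=(u,v,w)$ satisfy
\begin{equation}\label{eq:diagonal}
\Box_{a(k)}U_k=\sum_lB_{kl}(x,\p_x)U_l,\qquad \Box_a=\p_t^2-c_a^2\Delta_g,
\end{equation}
where $a(k)\in\{P,S\}$ and the $B_{kl}$ are first order operators independent of time.

Suppose that the claim fails. Then the level set of $\Phi$ through $(t_0,x_0)$ is non-characteristic there for both $\Box_a$. We use the following two facts \cite{Ta,Ho2}; see also \cite[Section 3]{LL}.

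First, convexification of $\Phi$ gives a quadratic polynomial $q$ which vanishes at $(t_0,x_0)$, is negative at all other nearby points of $\supp u$, and has this property. For small $\epsilon>0$, with $Q_\tau=e^{\epsilon\p_t^2/(2\tau)}e^{\tau q}$, there are $C,c>0$ such that
\[
\tau\|Q_\tau V\|_{1,\tau}^2\leq C\|Q_\tau\Box_aV\|_{L^2}^2+Ce^{-c\tau}\|e^{\tau q}V\|^2_{1,\tau}
\]
for large $\tau$ and all smooth $V$ supported near $(t_0,x_0)$. Here $\|V\|_{1,\tau}=\|V\|_{H^1}+\tau\|V\|_{L^2}$. Any sufficiently strong convexification and sufficiently small $\epsilon$ will do, so one choice serves both operators. Second, if $V$ has compact support and $\|Q_\tau V\|_{L^2}=O(e^{-c'\tau})$, then $q\leq-c'$ on $\supp V$.

We apply the estimate to $\chi U_k$, where $\chi$ is a cut-off function equal to one near $(t_0,x_0)$, and sum over $k$. The coefficients in \eqref{eq:diagonal} commute with $e^{\epsilon\p_t^2/(2\tau)}$, so that $\|Q_\tau B_{kl}V\|_{L^2}\leq C\|Q_\tau V\|_{1,\tau}$ up to an exponentially small multiple of $\|e^{\tau q}V\|_{1,\tau}$. These terms are absorbed for large $\tau$. The commutators with $\chi$ are supported in a compact set where $q<0$. Thus $Q_\tau(\chi U)$ decays exponentially, and $u$ vanishes near $(t_0,x_0)$. This is a contradiction.
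\end{proof}

The following consequences are standard.

\begin{lemma}\label{lem:speeds}
Let $u$ be a smooth solution of $\p_t^2u+Lu=0$ on $\R\times M$ with $Nu=0$.
\begin{enumerate}
\item If $u(0)$ and $\p_tu(0)$ are supported in $K$, then $u(t,x)=0$ when $d_P(x,K)>|t|$.
\item If $Z$ is an open subset of $M$ or of $\p M$, and $u=0$ on $(-t_0,t_0)\times Z$, then $u(t,x)=0$ when $|t|+d_S(x,Z)<t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is the usual energy estimate, since the Cauchy--Schwarz inequality gives $|\sigma(u)(\xi,v)|^2\leq(\lambda+2\mu)|\xi|^2|v|^2\langle\sigma(u),\eps(u)\rangle$.

In the second claim, if $Z\subset\p M$, then we enlarge the body slightly across $Z$ and extend $u$ by zero for $|t|<t_0$. So we may assume that $Z$ is open in the interior. Put
\[
\theta(x)=\min\big\{t_0,\ \inf\{|t|:(t,x)\in\supp u\}\big\}.
\]
It suffices to show that $\theta(z)\leq\theta(x)+d_S(z,x)$ for $x$ in a small interior $d_S$-ball of radius $R$ about $z$, and to chain this inequality along interior paths. We may assume that the right side is less than $t_0$. Let $H\colon[0,R)\to[0,\infty)$ be a smooth bijection with $H'>1$ that is close to the identity on $[0,d_S(z,x)]$, and let $\epsilon>0$ be small. The function $\sqrt{t^2+\epsilon^2}+H(d_S(z,\cdot))$ attains a minimum on $\supp u$, at a point with $|t|<t_0$. By Proposition \ref{prop:uc} this point lies over $z$, because elsewhere the differential $(\tau,\xi)$ of the function satisfies $\tau^2<1<h_S(\xi)$. Thus $\theta(z)\leq\theta(x)+\epsilon+H(d_S(z,x))$, as required.
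\end{proof}

\subsection{The normals of the support}

We set
\[
W(t)=\cos(t\sqrt{\LL_2})\,J=J\cos(t\sqrt{\LL_1}).
\]
Let $\Sigma\subset\R\times M_1\times M_2$ be the complement of the union of all open boxes $I\times O_1\times O_2$ such that $1_{O_2}W(t)1_{O_1}=0$ for $t\in I$. Finite speed of propagation extends to $L^2$ data by density, and it gives
\begin{equation}\label{eq:slice}
(0,x,y)\in\Sigma\quad\text{if and only if}\quad (x,y)\in F .
\end{equation}
The kernel of $W$ solves one elastic wave equation in $(t,x)$ and another in $(t,y)$. So a normal of $\Sigma$ has to be characteristic for both.

\begin{lemma}\label{lem:both}
Let $\Phi$ be smooth, and suppose that $\Phi|_\Sigma$ has a local maximum at $(t_1,x_1,y_1)$, where $x_1$ and $y_1$ are interior points. Then at this point
\[
h_{a,1}(x_1,d_x\Phi)=(\p_t\Phi)^2=h_{b,2}(y_1,d_y\Phi)\quad\text{for some } a,b\in\{P,S\}.
\]
\end{lemma}

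\begin{proof}
After subtracting a quadratic function we may assume that the maximum is strict. By the definition of $\Sigma$ there are smooth fields $f_k$, supported within distance $1/k$ of $x_1$, such that the support of $u_k(t)=W(t)f_k$ comes within distance $1/k$ of $(t_1,y_1)$. Since $f_k$ is in the domain of every power of $\LL_1$, the field $u_k$ is a smooth solution of $\p_t^2u+L_2u=0$. For every $(t,y)\in\supp u_k$ there is $x\in\supp f_k$ with $(t,x,y)\in\Sigma$.

Let $(s_k,y_k')$ maximize $\Phi(\cdot,x_1,\cdot)$ on the part of $\supp u_k$ in a fixed small closed ball about $(t_1,y_1)$. Every limit point $(s,y)$ of this sequence satisfies $(s,x_1,y)\in\Sigma$ and $\Phi(s,x_1,y)\geq\Phi(t_1,x_1,y_1)$. Hence the sequence converges to $(t_1,y_1)$. We apply Proposition \ref{prop:uc} at $(s_k,y_k')$ and pass to the limit. This gives the second equality. The first follows in the same way from $W(t)^*=\cos(t\sqrt{\LL_1})J^{-1}$.
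\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
We may assume that $(x_0,y_0)$ is the only maximum point of $\varphi$ on $F\cap K$, where $K$ is a small compact neighborhood of this point. Let $(t_k,x_k,y_k)$ maximize $\varphi(x,y)-kt^2$ on $\Sigma\cap([-1,1]\times K)$. Then
\[
\varphi(x_k,y_k)-kt_k^2\geq\varphi(x_0,y_0).
\]
Thus $t_k\to0$, and by \eqref{eq:slice} also $(x_k,y_k)\to(x_0,y_0)$. For large $k$, Lemma \ref{lem:both} gives $h_{a,1}(x_k,d_x\varphi)=h_{b,2}(y_k,d_y\varphi)$ for some $a$ and $b$. We pass to the limit along a subsequence on which $a$ and $b$ are constant.
\end{proof}

\section{Local determination of the body}\label{sec:local}

From now on the two bodies are as in Theorem \ref{thm:main}. We identify $\Gamma_1$ and $\Gamma_2$ by $\phi$, call this set $\Gamma$, and identify the vectors along it by $\phi_*$.

\subsection{The intertwining operator}

\begin{proposition}\label{prop:J}
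There is a unitary operator $J\colon\HH_1\to\HH_2$ with the following properties.
\begin{enumerate}
\item $J\LL_1=\LL_2J$. In particular $J$ maps $H^1$ onto $H^1$ and preserves the energy form.
\item $Ju=u$ on $\Gamma$ for all $u\in H^1(M_1)$.
\item If $u$ is smooth and $\supp u\cap\p M_1\subset\Gamma$, then $Ju$ is smooth on $M_2$ and $L_2Ju=JL_1u$. Moreover $N_2Ju=N_1u$ on $\Gamma$, and $N_2Ju=0$ on the rest of $\p M_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider either body. Let $\mathcal D$ consist of the states $u^f(T)$ with $f$ supported in $(0,T)\times\Gamma$. These are in the domain of $\LL$, and $\LL u^f(T)=-u^{\p_t^2f}(T)$.

We claim that $\mathcal D$ is a core for $\LL$. Let $v\in\HH$ be orthogonal to $(1+\LL)\mathcal D$, and put $w(t)=\LL^{-1/2}\sin(t\sqrt\LL)v$. This is an odd continuous function with values in $H^1$, and
\[
(u^f(T),v)=\int_0^T\!\!\int_\Gamma\langle f(t),w(T-t)\rangle\,dS\,dt .
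\]
Hence $(1-\p_t^2)w=0$ on $(0,T)\times\Gamma$. As $w(0)=0$, the trace of $w$ on $\Gamma$ is $\sinh t$ times a fixed field, and the equation holds on $(-T,T)\times\Gamma$. We mollify $(1-\p_t^2)w$ in time. By Lemma \ref{lem:speeds}(2) and \eqref{eq:time}, the result vanishes on all of $M$ near $t=0$. Differentiating at $t=0$, removing the injective factor $1+\LL$, and letting the mollifier shrink, we get $v=0$.

By \eqref{eq:green} the function $I(t,s)=(u^f(t),u^f(s))$ satisfies
\[
(\p_t^2-\p_s^2)I=\int_\Gamma\big(\langle f(t),\Lambda f(s)\rangle-\langle\Lambda f(t),f(s)\rangle\big)\,dS ,
\]
and it vanishes for $t\leq0$. So the data determine $I(T,T)$. Thus $Ju_1^f(T)=u_2^f(T)$ defines a linear isometry of $\mathcal D_1$ onto $\mathcal D_2$. It intertwines the operators and preserves the traces on $\Gamma$. Since the $\mathcal D_i$ are cores, its closure satisfies (1) and (2).

Let $u$ be as in (3). For $v\in H^1(M_2)$ we have
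\[
\EE_2(Ju,v)=\EE_1(u,J^{-1}v)=(JL_1u,v)+\int_\Gamma\langle N_1u,v\rangle\,dS .
\]
So $Ju$ is a weak solution of the boundary value problem stated in (3). The field $L_1u$ satisfies the same assumptions as $u$. Elliptic regularity and induction give $Ju\in H^{2k}$ for all $k$.
\end{proof}

We fix this operator $J$ and denote its support by $F$.

\subsection{The parameters on the measurement region}

The next lemma is a simple case of boundary determination, compare \cite{Ra1}.

\begin{lemma}\label{lem:boundary}
We have $\lambda_1=\lambda_2$, $\mu_1=\mu_2$ and $\rho_1=\rho_2$ on $\Gamma$.
\end{lemma}

\begin{proof}
Take boundary normal coordinates at a point of $\Gamma$, with the same tangential coordinates on both bodies and with $g_i(0)=I$. For $f\in C_0^\infty(\R^{n-1};\R^n)$ and small $\delta>0$ let $u_i^\delta\in H^1(M_i)$ solve
\[
\EE_i(u_i^\delta,v)+\delta^{-2}(u_i^\delta,v)=\delta^{-1}\int_\Gamma\langle f(\cdot/\delta),v\rangle\,dS,\qquad v\in H^1(M_i).
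\]
Then $Ju_1^\delta=u_2^\delta$, so the traces on $\Gamma$ agree. By the Korn and trace inequalities,
\[
\|\nabla u_i^\delta\|_{L^2}^2+\delta^{-2}\|u_i^\delta\|_{L^2}^2\leq C\delta^{n-2}.
\]
Hence $u_i^\delta(\delta\,\cdot)$ converges, weakly in $H^1$ on bounded sets, to the unique $H^1$ solution of $(L_i+1)u=0$, $N_iu=f$ in the half-space, with the coefficients frozen at the origin. The trace of this solution is obtained from $f$ by a continuous Fourier multiplier $\mathcal N_i(\xi')$ which tends to zero at infinity. We have shown that $\mathcal N_1=\mathcal N_2$.

For $\xi'=0$ the equations decouple, and
\[
\mathcal N_i(0)^{-2}=\rho_i\diag(\mu_i,\dots,\mu_i,\lambda_i+2\mu_i).
\]
Thus $(\lambda_2,\mu_2,\rho_2)=(k\lambda_1,k\mu_1,\rho_1/k)$ at the origin for some $k>0$. The dilation $x\mapsto x/k$ then gives $\mathcal N_2(\xi')=\mathcal N_1(k\xi')$. If $k\neq1$, it follows that $\mathcal N_1$ is the non-zero constant $\mathcal N_1(0)$, which is impossible.
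\end{proof}

\subsection{Local coordinates}

We treat the first step from $\Gamma$ and the later steps in the interior together.

\begin{definition}\label{def:contact}
Points $p_1\in M_1$ and $p_2\in M_2$, with charts centered at them in which $g_i(0)=I$, form a contact pair in either of the following cases.
\begin{itemize}
\item[(B)] $p_1=p_2\in\Gamma$, and the charts are boundary normal coordinates with the same tangential coordinates.
\item[(I)] Both points are interior. On $\{x_n<0\}$ the coordinate expressions of $g,\lambda,\mu,\rho$ are the same for the two bodies, and $Ju=u$ there for every $u\in\HH_1$.
\end{itemize}
\end{definition}

We fix a contact pair for the rest of this section. All statements are meant near the origin, and in case (B) the set $\{x_n\leq0\}$ is the hyperplane $\{x_n=0\}$. In both cases the metrics and the parameters agree at the origin. We fix a cut-off function $\chi$ which is supported in the first chart and equals one near the origin. We let $J$ act on matrices column by column.

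\begin{lemma}\label{lem:coordinates}
After a change of the coordinates and of the frame on $M_2$ we have
\begin{equation}\label{eq:normalized}
J(\chi I)=I,\qquad J(\chi x_jI)=x_jI+X_j,\qquad \tr X_j=0,\qquad j=1,\dots,n .
\end{equation}
Both changes are trivial on $\{x_n\leq0\}$, and the change of coordinates has differential $I$ at the origin.
\end{lemma}

\begin{proof}
Let $u$ be smooth and supported in the chart. Then $Ju$ is smooth and equals $u$ on $\{x_n\leq0\}$. If $u(0)=0$, then also $D(Ju)(0)=Du(0)$. This is clear in case (I). In case (B) the tangential derivatives agree, and so do the tractions. By Lemma \ref{lem:boundary} the two tractions at the origin are the same function of the first derivatives, and the coefficient of the normal derivative in it is invertible.

Put $G=J(\chi I)$ and $\Theta_j=\frac1n\tr\big(G^{-1}J(\chi x_jI)\big)$. On $\{x_n\leq0\}$ we have $G=I$ and $\Theta=\mathrm{id}$, and moreover $D\Theta(0)=I$. We take $\Theta$ as the new coordinates and the columns of $G$ as the new frame.
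\end{proof}

We use these coordinates and frames until the end of Section \ref{sec:locality}.

\begin{lemma}\label{lem:cone}
There is $C_1\geq1$ with the following property. If $(x,y)\in F$ and one of the two points is close to the origin, then so is the other, and
\begin{equation}\label{eq:cone}
|x-y|\leq C_1\max\{0,\min\{x_n,y_n\}\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z_n=0$ in case (B) and $z_n<0$ in case (I). Suppose that
\[
d_{S,1}(x,z)<t_0<d_{P,2}(y,z).
\]
Let $f\in C_0^\infty(M_2^{int})$ be supported near $y$. By Lemma \ref{lem:speeds}(1) the wave $\cos(t\sqrt{\LL_2})f$ vanishes near $z$ for $|t|<t_0$. Hence for these times $\cos(t\sqrt{\LL_1})J^{-1}f$ vanishes on a neighborhood of $z$ in $\Gamma$ or in $M_1$, respectively. By Lemma \ref{lem:speeds}(2), $J^{-1}f$ vanishes on a fixed neighborhood of $x$. Thus $(x,y)\notin F$.

By symmetry and continuity we get, for all $(x,y)\in F$ and all $z$ with $z_n\leq0$,
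\[
d_{P,2}(y,z)\leq d_{S,1}(x,z),\qquad d_{P,1}(x,z)\leq d_{S,2}(y,z).
\]
We take first $z=0$, and then the point of $\{z_n\leq0\}$ nearest to $x$ or to $y$.
\end{proof}

\subsection{Locality of the intertwining operator}\label{sec:locality}

Lemma \ref{lem:cone} confines $F$ to a cone around the diagonal. We now collapse this cone.

\begin{proposition}\label{prop:local}
In the coordinates and frames of Lemma \ref{lem:coordinates} we have $Ju=u$ for all $u$ supported sufficiently close to the origin.
\end{proposition}

We begin by magnifying the picture. For a small $\delta>0$ we replace the coordinates $x$ on both bodies by $x/\delta$, keep the frames, and multiply $L_i$ and $h_{a,i}$ by $\delta^2$. Below, all constants are independent of $\delta$, and $\delta$ is as small as needed. On bounded sets the coefficients of $L_i$ are bounded in every $C^k$, and
\begin{equation}\label{eq:frozen}
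h_{a,i}(x,\xi)=\bar c_a^{\,2}|\xi|^2+O(\delta|\xi|^2),\qquad \nabla_xh_{a,i}(x,\xi)=O(\delta|\xi|^2),
\end{equation}
where $\bar c_a$ is the common value of $c_{a,i}$ at the origin. The inequality \eqref{eq:cone} is unchanged. Because of it, the cut-off $\chi$ has no effect on bounded sets, and we write $Ju$ for $J(\chi u)$. The relations \eqref{eq:normalized} remain valid with rescaled $X_j$, and $J$ is uniformly bounded in the $L^2$ norms of the new coordinates.

We write $x=(x',x_n)$ and set
\[
\alpha=\frac12\cdot\frac{\bar c_P^{\,2}-\bar c_S^{\,2}}{\bar c_P^{\,2}+\bar c_S^{\,2}},\qquad
\psi(x)=x_n+\frac\alpha2\Big(\sqrt{1+|x'|^2}-1\Big).
\]
Then $0<\alpha<1/2$, $|\nabla\psi-e_n|\leq\alpha/2$ and $1\leq|\nabla\psi|\leq2$. The sets
\[
D_s=\{x:\ x_n\geq0,\ \psi(x)\leq s\},\qquad 0\leq s\leq s_*:=3+2C_1,
\]
are compact and convex. The difference of the travel time metrics is measured by
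\[
e(s)=\max\big\{|h_{a,1}(x,\xi)-h_{a,2}(x,\xi)|:\ x\in D_s,\ |\xi|=1,\ a\in\{P,S\}\big\}.
\]
By \eqref{eq:frozen} we have $e(s)\leq C\delta$. For a pair $(x,y)$ in the charts we write $z=(x+y)/2$.

\begin{lemma}\label{lem:barrier}
Let $1\leq s\leq s_*$, $0<r\leq C_1s_*$ and $\ell=\min\{r,1\}$. Suppose that $|x-y|\leq r$ for all $(x,y)\in F$ with $z\in D_s$. Then
\[
|x-y|\leq C\big(e(s)+\delta r\big)\quad\text{for all $(x,y)\in F$ with $z\in D_{s-\ell}$.}
\]
\end{lemma}

\begin{proof}
Put $\kappa=C_2(e(s)+\delta r)$, where $C_2$ is chosen below. For small $\delta$ we have $0<\kappa\leq1$. Choose a smooth function $H$ on $\R$ such that
\[
H(t)=\kappa t\ \text{ for } t\leq s-\ell,\qquad H(s)\geq r,\qquad \kappa\leq H'\leq1+2r/\ell .
\]
Let $\omega$ be a unit vector with $|\omega_n|=\alpha$. We claim that
\[
\varphi(x,y)=\omega\cdot(y-x)-H(\psi(z))
\]
is non-positive on the compact set of pairs $(x,y)\in F$ with $z\in D_s$.

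Otherwise $\varphi$ has a positive maximum on this set. At the maximum point we have $x\neq y$ and $\psi(z)<s$. By \eqref{eq:cone} also $x_n,y_n>0$. So $x$ and $y$ are interior points, and we have a local maximum of $\varphi|_F$. Theorem \ref{thm:normal} gives $a,b\in\{P,S\}$ with
\begin{equation}\label{eq:touch}
h_{a,1}(x,\omega+\zeta)=h_{b,2}(y,\omega-\zeta),\qquad \zeta=\tfrac12H'(\psi(z))\nabla\psi(z).
\end{equation}
Here $\kappa/2\leq|\zeta|\leq C$, with $C$ independent of $C_2$, and
\[
\tfrac14\alpha|\zeta|\leq|\omega\cdot\zeta|\leq\tfrac32\alpha|\zeta| .
\]
The upper bound implies
\[
\frac{\big||\omega+\zeta|^2-|\omega-\zeta|^2\big|}{|\omega+\zeta|^2+|\omega-\zeta|^2}=\frac{2|\omega\cdot\zeta|}{1+|\zeta|^2}\leq\frac32\alpha .
\]
If $a\neq b$, then by \eqref{eq:frozen} and \eqref{eq:touch} this quotient equals $2\alpha+O(\delta)$. Therefore $a=b$. We now move the base points in \eqref{eq:touch} to $z$, replace $h_{a,2}$ by $h_{a,1}$, and use the lower bound for $|\omega\cdot\zeta|$. This gives
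\[
\begin{split}
C\big(e(s)+\delta r\big)&\geq|h_{a,1}(z,\omega+\zeta)-h_{a,1}(z,\omega-\zeta)|\\
&\geq4\bar c_a^{\,2}|\omega\cdot\zeta|-C\delta|\zeta|\geq c\kappa ,
\end{split}
\]
where $C,c>0$ do not depend on $C_2$. For large $C_2$ this is a contradiction.

Thus $\omega\cdot(y-x)\leq\kappa s_*$ when $(x,y)\in F$ and $z\in D_{s-\ell}$. Since $n\geq2$, for any $w\in\R^n$ the maximum of $\omega\cdot w$ over the admissible $\omega$ is $\sqrt{1-\alpha^2}\,|w'|+\alpha|w_n|\geq\alpha|w|$. The lemma follows.
\end{proof}

The next lemma is an estimate in the opposite direction, with a gain in the exponent.

\begin{lemma}\label{lem:gain}
Let $1\leq s\leq2$ and $0<r\leq1$. Suppose that $|x-y|\leq r$ for all $(x,y)\in F$ with $y\in D_s$. Then
\[
e(s)\leq Cr^{9/5},\qquad\text{and}\qquad \|Ju-u\|_{L^2(D_s)}\leq Cr\|u\|_{C^1}\quad\text{for smooth } u,
\]
where the norm of $u$ is taken over a fixed bounded set.
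\end{lemma}

\begin{proof}
\emph{Step 1: $J$ is close to a first order operator.}
Let $X=\sum_jX_j\p_j$ and $R=J-I-X$. By \eqref{eq:normalized}, $J-I$ annihilates constant fields and $R$ annihilates affine fields. We cover $D_s$ by at most $Cr^{-n}$ closed sets $E\subset D_s$ of diameter at most $r$. If $E^*$ is the open $2r$-neighborhood of $E$, then \eqref{eq:cover} gives
\[
\|Jv\|_{L^2(E)}\leq C\|v\|_{L^2(E^*)}\leq Cr^{n/2}\sup_{E^*}|v| .
\]
Subtracting from $u$ its value at a point of $E$, we get $\|Ju-u\|_{L^2(E)}\leq Cr^{1+n/2}\|u\|_{C^1}$. In particular $\|X_j\|_{L^2(E)}\leq Cr^{1+n/2}$. Subtracting instead the first order Taylor polynomial, we get $\|Ru\|_{L^2(E)}\leq Cr^{2+n/2}\|u\|_{C^2}$. Summation of the squares proves the second claim of the lemma, and also
\begin{equation}\label{eq:L2}
\|X_j\|_{L^2(D_s)}\leq Cr,\qquad \|Ru\|_{L^2(D_s)}\leq Cr^2\|u\|_{C^2}.
\end{equation}

Let $u$ be a monomial $x^\gamma$ with $|\gamma|\leq3$ times a basis vector. Then $Ju(x)=\delta^{-|\gamma|}f(\delta x)$, where $f$ is smooth and independent of $\delta$. So each derivative of $Ju$ of order at least three is uniformly bounded. By \eqref{eq:cone} the norm of $Ju$ in $L^2(D_2)$ is bounded too. Hence $Ju$ is bounded in every $C^k(D_2)$, and so are $JL_1u=L_2Ju$, $X_j$, $Ru$ and $RL_1u$. For large $k$ the interpolation inequality
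\[
\|v\|_{C^4(D_s)}\leq C\|v\|_{L^2(D_s)}^{9/10}\|v\|_{C^k(D_s)}^{1/10}
\]
holds uniformly for $1\leq s\leq2$. With $\beta=r^{9/10}$ we obtain from \eqref{eq:L2} that
\begin{equation}\label{eq:C4}
\|X_j\|_{C^4(D_s)}\leq C\beta,\qquad \|Ru\|_{C^4(D_s)}+\|RL_1u\|_{C^4(D_s)}\leq C\beta^2 .
\end{equation}

The identity $L_2Ju=JL_1u$ reads
\[
\big(L_2-L_1+L_2X-XL_1\big)u=RL_1u-L_2Ru .
\]
The operator on the left has order at most three, so its coefficients are determined by its action on the monomials above. By \eqref{eq:C4} they are $O(\beta^2)$ in $C^2(D_s)$. It follows first that the coefficients of $L_2-L_1$ are $O(\beta)$, and then that those of $(L_2-L_1)X$ are $O(\beta^2)$. Therefore
\begin{equation}\label{eq:commutator}
L_2-L_1=[X,L_1]+O(\beta^2),
\end{equation}
where the error refers to the $C^2(D_s)$ norms of the coefficients.

\medskip
\emph{Step 2: the terms of order three.}
Let $-A_i(x,\p)$ be the second order part of $L_i$. The matrix $A_i(x,\xi)$ has the simple eigenvalue $h_{P,i}$ and the eigenvalue $h_{S,i}$ of multiplicity $n-1$. If $g$ denotes the rescaled metric of $M_1$, then
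\[
A_1(x,\xi)=c_{S,1}^2|\xi|_g^2\,I+(c_{P,1}^2-c_{S,1}^2)\,\xi^\sharp\otimes\xi .
\]
Write $X(\xi)=\sum_jX_j\xi_j$. The terms of order three in \eqref{eq:commutator} give $[X(\xi),\xi^\sharp\otimes\xi]=O(\beta^2)$ in $C^2(D_s)$.

We solve the corresponding exact equation in an orthonormal basis. Suppose that $Y(\xi)$ is linear in $\xi$, has zero trace, and commutes with $\xi\otimes\xi$ for all $\xi$. Then
\[
Y(\xi)\xi=Y(\xi)^T\xi=l(\xi)\xi
\]
for a scalar function $l$. The functions $l(\xi)\xi_1$ and $l(\xi)\xi_2$ are quadratic polynomials, so $l$ is linear. The trilinear form $\langle(Y(\xi)-l(\xi)I)v,w\rangle$ vanishes when $v=\xi$ or $w=\xi$, and hence it is alternating. Taking the trace gives $l=0$. So the solutions are exactly the three-forms.

In an orthonormal frame this is a linear algebraic equation with constant coefficients. Let $Y$ be the alternating part of $X$. We conclude that
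\[
X=Y+O(\beta^2),\qquad Y=O(\beta)\qquad\text{in } C^2(D_s).
\]

\medskip
\emph{Step 3: the terms of order two.}
The operator $[Y,L_1]$ has order at most two. Let $-Z(x,\p)$ be its second order part. By \eqref{eq:commutator}, for $|\xi|=1$,
\begin{equation}\label{eq:A2}
A_2=A_1+Z+O(\beta^2),\qquad Z=O(\beta).
\end{equation}
We claim that
\begin{equation}\label{eq:traces}
\tr Z(x,\xi)=0,\qquad \xi\big(Z(x,\xi)\xi^\sharp\big)=0 .
\end{equation}
Adding a term of order zero to $Y$ changes $Z$ by a commutator with $A_1$, and this affects neither quantity. So we may compute at the center of normal coordinates for $g$. If $B(x,\p)$ is the first order part of $L_1$ in these coordinates, then
\[
Z=\sum_j\big(Y_j\,\p_{x_j}A_1-\p_{\xi_j}A_1\,\p_{x_j}Y(\xi)\big)-[Y(\xi),B].
\]
At the center, $Y_j$ and $\p_{x_j}Y(\xi)$ are antisymmetric, while $\p_{x_j}A_1$ and $\p_{\xi_j}A_1$ are symmetric. This gives the first identity in \eqref{eq:traces}. The second follows from these symmetries, because $\xi$ is an eigenvector of $\p_{x_j}A_1$ and is annihilated by $Y(\xi)$ and $\p_{x_j}Y(\xi)$.

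We may assume that $r$ is small, since $e(s)\leq C$. The eigenvalue $h_{P,1}$ of $A_1$ is simple and uniformly separated from $h_{S,1}$. By \eqref{eq:traces}, its first order variation in the direction $Z$ vanishes. So \eqref{eq:A2} shows that the largest eigenvalue of $A_2$ is $h_{P,2}=h_{P,1}+O(\beta^2)$. Taking the trace in \eqref{eq:A2} then gives $h_{S,2}=h_{S,1}+O(\beta^2)$. Thus $e(s)\leq C\beta^2=Cr^{9/5}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $\mathcal P(s,r)$ be the statement that $|x-y|\leq r$ for all $(x,y)\in F$ such that $y\in D_s$ or $z\in D_s$.

By \eqref{eq:cone} we may apply Lemma \ref{lem:barrier} with $s=s_*$ and $r=C_1s_*$. It gives $|x-y|\leq C\delta$ for $z\in D_{s_*-1}$. If $y\in D_2$, then \eqref{eq:cone} gives $|z-y|\leq C_1$, so $z\in D_{s_*-1}$. Thus $\mathcal P(2,r_0)$ holds with $r_0=C\delta$.

Suppose that $\mathcal P(s,r)$ holds with $1\leq s\leq2$ and $0<r\leq r_0$. By Lemmas \ref{lem:gain} and \ref{lem:barrier}, every pair in $F$ with $z\in D_{s-r}$ satisfies
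\[
|x-y|\leq C(r^{9/5}+\delta r)\leq r/2,
\]
provided that $\delta$ is small. If $y\in D_{s-2r}$, then $|z-y|\leq r/2$, so $z\in D_{s-r}$. Therefore $\mathcal P(s-2r,r/2)$ holds.

We fix $\delta$ so that also $4r_0\leq1$. By induction $\mathcal P(1,2^{-k}r_0)$ holds for every $k$. Lemma \ref{lem:gain} now gives $Ju=u$ on $D_1$ for smooth $u$, and the same holds on $\{x_n\leq0\}$. Together these sets form a neighborhood of the origin. If $u$ is supported close enough to the origin, then $Ju$ is supported in this neighborhood by Lemma \ref{lem:cone}. The claim follows by density.
\end{proof}

\subsection{Determination of the metric and the parameters}

\begin{proposition}\label{prop:iso}
Let $(p_1,p_2)$ be a contact pair. There are neighborhoods $O_i$ of $p_i$ and an isomorphism $\Psi\colon O_1\to O_2$ such that $Ju=\Psi_*u$ for all $u\in\HH_1$ that vanish outside $O_1$. In case (B) we have $\Psi=\phi$ on $\Gamma\cap O_1$.
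\end{proposition}

\begin{proof}
Let $\Psi$ be the identity map in the coordinates of Lemma \ref{lem:coordinates}, restricted to a small ball or half-ball $O_1$. We pull the second body back to $O_1$ by $\Psi$. By Proposition \ref{prop:local}, $J$ becomes a smooth automorphism $G$ of the tangent bundle, and $L_2G=GL_1$. So the principal symbols are conjugate by $G$. Their eigenvalues agree, whence $g_2=e^{2\theta}g_1$ for a smooth function $\theta$. Their simple eigenvectors show that $G\xi^\sharp$ is parallel to $\xi^\sharp$ for all $\xi$, whence $G=mI$ for a smooth function $m$. On $\{x_n\leq0\}$ we have $m=1$ and $\theta=0$. In case (B) this is seen by testing with vectors tangent to $\Gamma$. In particular $m>0$.

The unitarity of $J$ and the equality of the eigenvalues give
\begin{equation}\label{eq:scaling}
\rho_1=m^2e^{(n+2)\theta}\rho_2,\qquad \lambda_1=m^2e^{n\theta}\lambda_2,\qquad \mu_1=m^2e^{n\theta}\mu_2 .
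\end{equation}
It remains to show that $m=1$ and $\theta=0$. We drop the index $1$ and put $a=\nabla\log m$ and $b=\nabla\theta$. As endomorphisms, the two strains are related by
\[
\eps_2(mu)=m\big(\eps(u)+K(u)\big),\qquad K(u)=\tfrac12(a\otimes u+u\otimes a)+\langle b,u\rangle I .
\]
Let $u$ be compactly supported in the interior of $O_1$. By \eqref{eq:scaling}, the identity $\EE_2(mu,mu)=\EE(u,u)$ becomes
\[
\int\Big(2\lambda\langle a+nb,u\rangle\Div u+4\mu\,\eps(u)(a,u)+4\mu\langle b,u\rangle\Div u+q(u)\Big)dV=0,
\]
where $q(u)=\lambda(\tr K(u))^2+2\mu|K(u)|^2$. Integration by parts in the second term gives
\begin{equation}\label{eq:gauge}
\int\Big(2\langle v,u\rangle\Div u+q(u)-\Div(\mu a)|u|^2-2\langle\nabla_u(\mu a),u\rangle\Big)dV=0,
\end{equation}
with $v=(\lambda-\mu)a+(n\lambda+2\mu)b$.

The symmetric differential operator of the quadratic form \eqref{eq:gauge} must vanish. It has order one, and its principal symbol is a non-zero multiple of $v\otimes\xi-\xi\otimes v$. As $n\geq2$, we get $v=0$. By \eqref{eq:positive} this implies $|b|\leq C|a|$. The remaining integrand in \eqref{eq:gauge} now vanishes pointwise, so
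\[
2\nabla^2\log m+(\Delta_g\log m)\,g=O(|a|).
\]
Taking the trace and substituting back, we obtain $|\nabla a|\leq C|a|$.

Next we show that $a(0)=0$. In case (I) this is clear. In case (B) the fields $a$ and $b$ are normal along $\Gamma$. If $u$ is tangential along $\Gamma$, then Proposition \ref{prop:J}(3) gives
\[
0=N_2(mu)-Nu=\mu\langle a,\nu\rangle u\quad\text{on }\Gamma .
\]
So $a(0)=0$ in both cases, and Gr\"onwall's inequality along rays from the origin yields $a=0$. Then $b=0$ as well. Thus $m=1$ and $\theta=0$, and \eqref{eq:scaling} shows that $\Psi$ is an isomorphism.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $V_1$ be the union of all open sets $O_1\subset M_1$ for which there is an isomorphism $\Psi$ onto an open set $O_2\subset M_2$ such that $Ju=\Psi_*u$ for all $u$ that vanish outside $O_1$. Let $V_2$ be the union of the corresponding sets $O_2$. Since $J$ is unitary, for such sets we have
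\begin{equation}\label{eq:restriction}
(Ju)|_{O_2}=\Psi_*(u|_{O_1})\quad\text{for all } u\in\HH_1 .
\end{equation}
Both $F\cap(O_1\times M_2)$ and $F\cap(M_1\times O_2)$ are equal to the graph of $\Psi$. Hence the local maps fit together to an isomorphism $\Psi\colon V_1\to V_2$. By case (B) of Proposition \ref{prop:iso}, the set $V_1$ contains $\Gamma_1$, and $\Psi=\phi$ there.

\begin{lemma}\label{lem:global}
We have $M_i^{int}\subset V_i$ for $i\in\{1,2\}$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $i=1$. Suppose that the claim fails. The set $M_1^{int}$ is connected and meets $V_1$. So there is a small geodesic ball $B\subset V_1$, with center $q$ and with closure in $M_1^{int}$, whose smooth boundary contains a point $p_1\notin V_1$. The map $\Psi$ takes the radial geodesic from $q$ towards $p_1$ to a geodesic of $M_2^{int}$. Let $p_2\in M_2$ be its limit point.

We show that $p_2$ is an interior point. Choose $u\in C_0^\infty(M_1^{int})$ with $\eps_1(u)=g_1$ at $p_1$. Then $\sigma_1(u)=(n\lambda_1+2\mu_1)g_1$ at this point. The field $Ju$ is smooth on $M_2$, and it equals $\Psi_*u$ on $\Psi(B)$ by \eqref{eq:restriction}. By continuity, $\sigma_2(Ju)$ is a positive multiple of $g_2$ at $p_2$. But $N_2Ju=0$ on $\p M_2$ by Proposition \ref{prop:J}(3). Thus $p_2\notin\p M_2$.

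Consequently the map $\exp_{\Psi(q)}\circ\, d\Psi_q\circ\exp_q^{-1}$ extends $\Psi|_B$ smoothly to a neighborhood of $p_1$. By continuity its differential at $p_1$ is a linear isometry. Choose a chart at $p_1$ in which $B=\{x_n<0\}$ and $g_1(0)=I$, and transport it to $p_2$ by this extension. By \eqref{eq:restriction} we obtain a contact pair of type (I). Proposition \ref{prop:iso} gives $p_1\in V_1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:global}, $\Psi$ is an isomorphism of $M_1^{int}$ onto $M_2^{int}$. It therefore extends to a distance preserving bijection between the completions $M_1$ and $M_2$. The extension preserves the distance to the boundary. So it maps a hypersurface parallel and close to $\p M_1$ diffeomorphically onto the corresponding hypersurface of $M_2$, and it takes the geodesics normal to the first to the geodesics normal to the second. Hence $\Psi$ is a diffeomorphism up to the boundary. By continuity it preserves $g$, $\lambda$, $\mu$ and $\rho$ on all of $M_1$, and it equals $\phi$ on $\Gamma_1$.
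\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:euclid}]
An isometry between connected Euclidean domains is the restriction of a rigid motion. The isometry of Theorem \ref{thm:main} fixes the points of $\Gamma$ and their normals, so it is the identity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be1} M.~I. Belishev. An approach to multidimensional inverse problems for the wave equation. \emph{Dokl. Akad. Nauk SSSR}, 297:524--527, 1987.

\bibitem{Be2} M.~I. Belishev. Recent progress in the boundary control method. \emph{Inverse Problems}, 23:R1--R67, 2007.

\bibitem{BK} M.~I. Belishev and Y.~V. Kurylev. To the reconstruction of a Riemannian manifold via its spectral data (BC-method). \emph{Comm. Partial Differential Equations}, 17:767--804, 1992.

\bibitem{BL} M.~I. Belishev and I.~Lasiecka. The dynamical Lam\'e system: regularity of solutions, boundary controllability and boundary data continuation. \emph{ESAIM Control Optim. Calc. Var.}, 8:143--167, 2002.

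\bibitem{Bh} S.~Bhattacharyya. Local uniqueness of the density from partial boundary data for isotropic elastodynamics. \emph{Inverse Problems}, 34:125001, 2018.

\bibitem{CJ} W.~Chen and J.~Jost. A Riemannian version of Korn's inequality. \emph{Calc. Var. Partial Differential Equations}, 14:517--530, 2002.

\bibitem{HNZ} M.~V. de~Hoop, G.~Nakamura, and J.~Zhai. Unique recovery of piecewise analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann map. \emph{SIAM J. Appl. Math.}, 79:2359--2384, 2019.

\bibitem{DD} H.~Diao and U.~Durdiev. Logarithmic stability for the inverse boundary problem in three-dimensional isotropic elasticity. arXiv:2610.24053, 2026.

\bibitem{EINT} M.~Eller, V.~Isakov, G.~Nakamura, and D.~Tataru. Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems. In \emph{Nonlinear partial differential equations and their applications, Coll\`ege de France Seminar XIV}, pages 329--349. North-Holland, 2002.

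\bibitem{ER} G.~Eskin and J.~Ralston. On the inverse boundary value problem for linear isotropic elasticity. \emph{Inverse Problems}, 18:907--921, 2002.

\bibitem{GL} I.~M. Gel'fand and B.~M. Levitan. On the determination of a differential equation from its spectral function. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 15:309--360, 1951.

\bibitem{HU} S.~Hansen and G.~Uhlmann. Propagation of polarization in elastodynamics with residual stress and travel times. \emph{Math. Ann.}, 326:563--587, 2003.

\bibitem{Ho1} L.~H\"ormander. \emph{The analysis of linear partial differential operators I}. Springer, second edition, 1990.

\bibitem{Ho2} L.~H\"ormander. On the uniqueness of the Cauchy problem under partial analyticity assumptions. In \emph{Geometrical optics and related topics}, pages 179--219. Birkh\"auser, 1997.

\bibitem{ISS} J.~Ilmavirta, T.~Saksala, and H.~Schl\"uter. Travel time tomography for elliptically anisotropic elastic planar media. arXiv:2610.13747, 2026.

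\bibitem{ISY} J.~Ilmavirta, T.~Saksala, and L.~Yan. Rigidity of homogeneous Lam\'e systems. arXiv:2602.08860, 2026.

\bibitem{IY} O.~Y. Imanuvilov and M.~Yamamoto. Global uniqueness in inverse boundary value problems for the Navier--Stokes equations and Lam\'e system in two dimensions. \emph{Inverse Problems}, 31:035004, 2015.

\bibitem{Iv} S.~Ivanov. Distance difference functions on non-convex boundaries of Riemannian manifolds. arXiv:2008.13153, 2020.

\bibitem{KKL} A.~Katchalov, Y.~Kurylev, and M.~Lassas. \emph{Inverse boundary spectral problems}. Chapman \& Hall/CRC, 2001.

\bibitem{KLS} Y.~Kurylev, M.~Lassas, and E.~Somersalo. Maxwell's equations with a polarization independent wave velocity: direct and inverse problems. \emph{J. Math. Pures Appl.}, 86:237--270, 2006.

\bibitem{KOP} Y.~Kurylev, L.~Oksanen, and G.~P. Paternain. Inverse problems for the connection Laplacian. \emph{J. Differential Geom.}, 110:457--494, 2018.

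\bibitem{LL} C.~Laurent and M.~L\'eautaud. Lectures on unique continuation for waves. arXiv:2307.02155, 2023.

\bibitem{NU} G.~Nakamura and G.~Uhlmann. Global uniqueness for an inverse boundary problem arising in elasticity. \emph{Invent. Math.}, 118:457--474, 1994. Erratum, 152:205--207, 2003.

\bibitem{OA} OpenAI. Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch; Determination of a metric and a unitary connection from one boundary patch. Preprints, github.com/openai/math, 2026.

\bibitem{PS} E.~Pavlechko and T.~Saksala. Uniqueness of the partial travel time representation of a compact Riemannian manifold with strictly convex boundary. arXiv:2201.01887, 2022.

\bibitem{Ra1} L.~V. Rachele. Boundary determination for an inverse problem in elastodynamics. \emph{Comm. Partial Differential Equations}, 25:1951--1996, 2000.

\bibitem{Ra2} L.~V. Rachele. An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior. \emph{J. Differential Equations}, 162:300--325, 2000.

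\bibitem{Ra3} L.~V. Rachele. Uniqueness of the density in an inverse problem for isotropic elastodynamics. \emph{Trans. Amer. Math. Soc.}, 355:4781--4806, 2003.

\bibitem{SUV} P.~Stefanov, G.~Uhlmann, and A.~Vasy. Local recovery of the compressional and shear speeds from the hyperbolic DN map. \emph{Inverse Problems}, 34:014003, 2018.

\bibitem{Ta} D.~Tataru. Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem. \emph{Comm. Partial Differential Equations}, 20:855--884, 1995.

\bibitem{UZ} G.~Uhlmann and J.~Zhai. Determination of hyperelastic parameters with non-trapping wavespeeds. arXiv:2609.19594, 2026.

\end{thebibliography}

\end{document}
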